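# On the cohomology of Deligne–Lusztig varieties of classical groups

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $G$ be a connected reductive group over an algebraic closure $\mathbf k$ of $\mathbf F_q$, with Frobenius map $F$. The virtual representations of $G^F$ carried by the varieties of [DL] have long been understood. Much less is known about the individual cohomology groups. They were found for Coxeter elements in [L1], in rank two in [DMR], and for a family of varieties of $GL_n$ in [Du], [BDR].

Broué's programme singles out varieties $Y_\nu$, indexed by a rational number $\nu\ge0$ and a Levi subgroup $L$ (see [BM], [DM] and 1.1). Broué and Michel conjectured that different cohomology groups of $Y_\nu$ have no common constituent. Craven [C] made this precise. Let $(L,\lambda)$ be a unipotent cuspidal pair in the sense of [BMM]. He conjectured that a character $\rho$ can occur in $H^i_c(Y_\nu)\otimes_{L^F}\lambda$ only for
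$$i=2\dim Y_\nu-\pi_\nu(\rho)+\pi_\nu(\lambda),$$
where $\pi_\nu$ is defined below.

We prove this conjecture for all classical groups, all $q$ and all $\nu$ (4.6). It follows from Theorem 4.1, which lifts Asai's hook formula from virtual characters to individual cohomology groups with their weights. The same theorem gives the cohomology of the Deligne–Lusztig variety of any element of minimal length in an elliptic class of a classical Weyl group (4.7). For exceptional groups we prove the conjecture only when $2\nu$ is an integer (2.3). The coefficients have characteristic zero throughout.

In Section 1 we use convolution, much as in [L3, §40], to relate the varieties of three neighbouring slopes by an exact sequence. This sequence is modelled on the skein relation on a torus used by Morton and Samuelson [MS]. Section 2 treats half-integral slopes by means of two-sided cells; cells were first applied to the full twist in this setting in [BDR]. Section 3 contains the combinatorics, and Section 4 the induction. Our rule resembles Neguţ's rational Pieri rule [N]. A link between such operators and finite classical groups has been proposed by Dudas and Rouquier (see [R]).

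*Notation.* Coefficients are in $\bar{\mathbf Q}_\ell$. Varieties and complexes are defined over some finite field, to which weights refer. We write $\langle n\rangle=[n](n/2)$. For a complex $M$ of vector spaces, $M^j_\omega$ is the part of weight $\omega$ in $H^j(M)$; it has *bidegree* $(j,\omega)$. The number of positive roots of $G$ is $N_G$.

Let $f(u)$ be a rational function whose zeros and poles other than $0,\infty$ are roots of unity. Let $a(f)$ be its valuation and $A(f)$ its degree. Let $\delta_\nu(f)$ be the sum of the orders of $f$ at $e^{2\pi it}$ for $0\le t\le\nu$, with the end points counted one half, and let $\delta_0=0$. Put
$$\pi_\nu(f)=\nu(a(f)+A(f))+\delta_\nu(f).$$
For a unipotent character $\rho$ with degree polynomial $D_\rho$, we write $a_\rho,A_\rho,\pi_\nu(\rho)$ for these invariants of $D_\rho$. We set $g_\rho=N_G-a_\rho-A_\rho$.

## Contents

1. Paths and convolution.
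2. Half twists and two-sided cells.
3. Symbols and the function $\pi_\nu$.
4. The functors $H_\nu$.

## 1. Paths and convolution

**1.1.** Let $T$ be an $F$-stable maximal torus and $V=\mathrm{Hom}(\mathbf k^*,T)\otimes\mathbf C$. Then $F$ acts on $V$ as $q\phi$, with $\phi$ of finite order. Let $L\supset T$ be an $F$-stable Levi subgroup. Let $V_L^\circ$ be the set of vectors killed by the roots of $L$ and by no other root. A real vector in $V_L^\circ$ determines a parabolic subgroup with Levi subgroup $L$.

A *path* for $L$ is a piecewise smooth map $x:\mathbf R\to V_L^\circ$ with $x(t+1)=\phi x(t)$. It is *positive* if, for each root $\alpha$ outside $L$, the number $\alpha(x(t))$ turns strictly counterclockwise whenever it is purely imaginary.

After a small perturbation, $\mathrm{Re}\,x(t)$ crosses the walls one at a time. For $0\le t\le1$ we obtain parabolic subgroups $P_0,\dots,P_r=F(P_0)$, with unipotent radicals $U_i$. For positive $x$ put
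$$Y(x)=\{(g_iU_i)_{0\le i\le r}\ ;\ g_{i-1}^{-1}g_i\in U_{i-1}U_i,\ g_rU_r=F(g_0U_0)\}.$$
This variety is smooth of dimension $l=\sum\dim U_i/(U_{i-1}\cap U_i)$, and $G^F\times L^F$ acts on it. We set
$$H(x)=R\Gamma_c(Y(x))\langle l\rangle,\qquad H(x)(\rho,\lambda)=\mathrm{Hom}_{G^F}(\rho,H(x)\otimes_{L^F}\lambda).$$
Bidegree $(j,\omega)$ thus means weight $l+\omega$ in $H_c^{l+j}$.

Suppose that $x_0\in V_L^\circ$ and $\phi x_0=e^{2\pi i\nu}x_0$. If $\nu=0$, take $\mathrm{Re}\,x_0\in V_L^\circ$. Then $x(t)=e^{2\pi i\nu t}x_0$ is a positive path, said to be *of slope* $\nu$. It has $l=2\nu(N_G-N_L)$, and $Y(x)$ is the variety $Y_\nu$ of the Introduction. For $\nu\le1/2$ it is the variety defining Lusztig induction from $L\subset P_0$.

**1.2.** The following two operations are standard (see [DL, 1.6], [DM]).

(i) If no root changes sign twice along $P_{i-1},P_i,P_{i+1}$, then omitting $g_iU_i$ is an isomorphism.

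(ii) The map $(g_0U_0,\dots,g_rU_r)\mapsto(g_1U_1,\dots,g_rU_r,F(g_1U_1))$ is an equivariant universal homeomorphism onto the variety of the shifted sequence.

In a generic homotopy of positive paths, the sequence changes only when $\mathrm{Re}\,x$ passes a face of codimension two or a crossing passes $t=0$. Hence:

(a) *$H(x)$ is unchanged by a homotopy through positive paths.*

In particular, for $\nu>0$ it does not depend on the choice of $x_0$.

**1.3.** Let $x$ be a positive path for $L$ in $G$. Let $x'$ be a positive path for a Levi subgroup $M$ in $L$. For small $\epsilon>0$ we have:

(a) *$x+\epsilon x'$ is a positive path for $M$ in $G$, and $H(x+\epsilon x')\cong H(x)\otimes_{L^F}H(x')$.*

By 1.2(a) we may reparametrize so that first $x'$ moves and then $x$. Let $(g_i)_{i\le r}$ and $(h_j)_{j\le s}$ represent points of $Y(x)$ and $Y(x')$. Send them to $(g_0h_0,\dots,g_0h_s,g_1h_s,\dots,g_rh_s)$. By Lang's theorem for $L$, this identifies $Y(x)\times_{L^F}Y(x')$ with the variety of the reparametrized path, which gives (a).

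**1.4.** In the rest of this section $G=G_n$ is classical. Put $e=1$ for $GL_n,GU_n$, and $e=2$ for $Sp_{2n},SO_{2n+1},SO^\pm_{2n}$. Define a lattice $\Gamma\subset\mathbf Z^2$, of index $2/e$, as follows:

- $\Gamma=\{(d,m);\ m\text{ even}\}$ for $GL_n$;
- $\Gamma=\{(d,m);\ m\equiv d\bmod2\}$ for $GU_n$;
- $\Gamma=\mathbf Z^2$ if $e=2$.

The *vector of slope* $\nu$ is the primitive vector $(d,m)\in\Gamma$ with $d>0$ and $m/d=2\nu$.

Identify $V=\mathbf C^n$, and let $L=Z\times G'$ with $Z$ a torus of rank $d$ and $G'=G_{n-d}$. We consider paths which involve only the first $d$ coordinates and for which $x_1^e,\dots,x_d^e$ are distinct and nonzero. If all $|x_i|=1$, the points $(t,\arg x_i(t)/\pi)$ trace disjoint closed curves in $\mathbf R^2/\Gamma$. Conversely, such curves determine a path, together with the action of $\phi$ on these coordinates.

A straight line of direction $(d,m)$ gives a path of slope $\nu$, with $|Z^F|=q^d-(-1)^m$. For even orthogonal groups, the signs of $G$ and $G'$ differ by $(-1)^m$. This path defines a functor $H_\nu$ from unipotent representations of $G'^F$ to bigraded representations of $G^F$. For even orthogonal groups we identify representations which are conjugate under the full orthogonal group.

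**1.5.** Call a path as in 1.4 *admissible* if each $x_i$ turns strictly counterclockwise whenever it is purely imaginary. Negative crossings can then occur only on the walls $\mathrm{Re}\,x_i=\pm\mathrm{Re}\,x_j$, which we call *simple*. We extend $H$ to admissible paths.

Let $\mathcal F_P=G/ZU_P$. Let $A_{P,P'}$ be the constant sheaf on the locus $g^{-1}g'\in ZU_PU_{P'}$ in $\mathcal F_P\times\mathcal F_{P'}$, extended by zero and shifted by $\langle\dim U_P/(U_P\cap U_{P'})\rangle$. We convolve such kernels using direct image with compact support.

Suppose that a single simple wall separates $P$ and $P'$. The corresponding $SL_2$ commutes with $G'$, and a representative of its reflection identifies $\mathcal F_{P'}$ with $\mathcal F_P$. It also defines a $\mathbf P^1$-fibration of $\mathcal F_P$. Let $\iota$ be the inclusion of the complement of the diagonal in the fibre square. Then $A_{P,P'}=\iota_!\bar{\mathbf Q}_\ell\langle1\rangle$. This kernel is invertible, with inverse $\iota_*\bar{\mathbf Q}_\ell\langle1\rangle$.

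Attach $A_{P,P'}$ to a positive crossing and $A_{P',P}^{-1}$ to a negative one. Let $K$ be the product of these kernels along the path, and put $H(x)=R\Gamma_c(\mathcal F_{P_0},(1,F)^*K)$. This is a complex of $G^F\times G'^F$-modules. For a positive path it is the $Z^F$-invariant part of the earlier $H(x)$. We claim:

(a) *$H(x)$ is unchanged by a homotopy through admissible paths.*

A crossing which passes $t=0$ is handled as in 1.2(ii). A tangency with a wall can only involve a simple wall, and it creates a kernel next to its inverse.

Now let $\mathrm{Re}\,x$ pass a face of codimension two. The sign of the crossing of the wall of $\alpha$ is that of $-\alpha(\mathrm{Re}\,\dot x)\alpha(\mathrm{Im}\,x)$. So the negative crossings come last on one way around the face and first on the other. After multiplying by their inverses, the required identity says that two positive ways around the face have the same kernel. This is 1.2(i), and (a) follows.

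**1.6.** Let $(d_1,m_1),(d_2,m_2)$ be a basis of $\Gamma$ with $d_i>0$ and slopes $0\le\nu_1<\nu_2$. Let $\nu$ be the slope of their sum $(d,m)$. Fix $\rho,\lambda$ and put
$$M=H_\nu(\rho,\lambda),\qquad M^+=(H_{\nu_2}H_{\nu_1})(\rho,\lambda),\qquad M^-=(H_{\nu_1}H_{\nu_2})(\rho,\lambda).$$

(a) *For each $\omega$ there is a long exact sequence*
$$\cdots\to(M^-)^{j-1}_\omega\to M^j_{\omega+1}\oplus M^{j-1}_{\omega-1}\to(M^+)^j_\omega\to(M^-)^j_\omega\to\cdots.$$

Take straight lines in general position in $\mathbf R^2/\Gamma$ with the two given directions. They meet exactly once. Form an admissible path from them, giving the coordinates on the $i$-th line absolute value $r_i$, where $r_1\neq r_2$. By 1.5(a) and 1.3(a), this path computes $M^+$ if $r_2>r_1$ and $M^-$ if $r_2<r_1$.

At $r_1=r_2$ there is one collision, on a simple wall. All other crossings are positive, since on the unit circle $\arg(x_i\pm x_j)$ is, up to a constant, the mean of $\arg x_i$ and $\arg x_j$. So for $r_2$ close to $r_1$ the two kernels are $K'*A^{\pm1}*K''$, where $K',K''$ are positive and $A$ belongs to a simple wall. The exponent is $+1$ when $r_2>r_1$.

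The kernel $K'*K''$ belongs to the curve obtained by resolving the intersection point. This is a simple closed curve of class $(d,m)$, whose lift is the graph of a nondecreasing function $y$ with $y(t+d)=y(t)+m$. Let $(t_0,y_0)\in\Gamma$ not be a multiple of $(d,m)$. Then $y(t+t_0)-y(t)-y_0$ never vanishes, so it has the sign of its mean value. Hence linear interpolation between $y$ and the straight line passes through simple curves. It follows that $K'*K''$ computes $M$.

The fibre of $\iota_!\bar{\mathbf Q}_\ell\langle1\rangle\to\iota_*\bar{\mathbf Q}_\ell\langle1\rangle$ is supported on the diagonal. It is an extension of constant sheaves of bidegrees $(0,-1)$ and $(1,1)$. The class of this extension is the Chern class of the line bundle attached to a character of $Z$. Such a line bundle is trivial on the variety $Y$ of the resolved path, by the definition of $Y$. The extension therefore splits on cohomology, and we obtain (a).

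We record a consequence.

(b) *If no two weights of $M^+\oplus M^-$ differ by $2$, then $M=0$ and $M^+\cong M^-$.*

## 2. Half twists and two-sided cells

**2.1.** In this section $G$ is arbitrary. Let $W$ be its Weyl group, $w_0$ the longest element, and $\mathcal B$ the flag manifold. We use $G$-equivariant mixed complexes on $\mathcal B\times\mathcal B$ under convolution.

Let $T_w$ and $C_w$ be the extension by zero and the intersection complex of the orbit $\mathcal O_w$, both shifted by $\langle l(w)\rangle$. The $T_w$ are invertible and satisfy the braid relations. Put
$$R(K)=R\Gamma(\mathcal B,(1,F)^*K),\qquad R_\rho(K)=\mathrm{Hom}_{G^F}(\rho,R(K)).$$

The graph of $F$ is transversal to the orbits. So $R$ commutes with Verdier duality, normalized to fix each $C_w$. This duality commutes with convolution and takes $T_{w_0}$ to $T_{w_0}^{-1}$. The complex $R(C_w)$ is pure of weight zero.

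We use three known results. Here $\mathbf a$ is Lusztig's $a$-function, and "lower" refers to the two-sided order in which $w_0$ is lowest.

(a) *A unipotent character $\rho$ has a two-sided cell $\mathbf c$ such that $R_\rho(C_z)\ne0$ for some $z\in\mathbf c$, while $R_\rho(C_y)=0$ for $y$ lower than $\mathbf c$. For $z\in\mathbf c$ we have $\mathbf a(z)=N_G-A_\rho$ and $\mathbf a(zw_0)=a_\rho$.* See [L2, 4.23, 4.26 and Ch. 5, 6].

(b) *Modulo lower cells, $C_z*T_{w_0}$ is $C_{z'}$ placed in bidegree $(\mathbf a(z),\mathbf a(z)-\mathbf a(zw_0))$, where $z\mapsto z'$ is a permutation of the cell.* The class in the Hecke algebra is computed in [Ma]. For the cohomological degree see [BFO, Remark 4.3] and [Lo, §3].

(c) *Let $[K]$ be the class of $K$ in the Hecke algebra, and $\varphi$ the automorphism induced by $F$. Then*
$$\sum_{j,\omega}(-1)^j\dim R_\rho(K)^j_\omega\,v^\omega=\sum_E\langle\rho,R_E\rangle\,\mathrm{tr}([K]\varphi,E_v).$$
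Here $E$ runs over the $\varphi$-stable irreducible representations of $W$, with chosen extensions, and $R_E$ is the corresponding uniform almost character. See [L2, 3.8].

In (c) only the $E$ in the family of $\rho$ contribute, and $[T_{w_0}]^2$ acts on these by $v^{2g_\rho}$. We write $g_E$ for this common value $g_\rho$.

**2.2.** Let $k\ge0$. We claim:

(a) *For any $w$, every bidegree $(j,\omega)$ of $R_\rho(C_w*T_{w_0}^k)$ satisfies $j-\omega=ka_\rho$.*

Let $K_1=C_{w_1}*T_{w_0}^{-k}$ and $K_2=C_{w_2}*T_{w_0}^k$. We first show that $(R(K_1)\otimes R(K_2))^{G^F}$ has weights $\le0$, that is, $\omega\le j$ in all its bidegrees.

This complex is the invariant cohomology of $\mathcal B\times\mathcal B$ with coefficients in $K_1(B_1,FB_1)\otimes K_2(B_2,FB_2)$. It suffices to bound the invariant cohomology with compact support of each orbit $\mathcal O_y=G/S$. Here $S=B_1^0\cap B_2^0$ for a fixed pair $(B_1^0,B_2^0)$ in the orbit.

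For a $\mathbf G_m$-torsor $X'\to X$ there is an exact sequence
$$H_c^{i+2}(X')\to H_c^i(X)(-1)\to H_c^{i+2}(X).$$
By descending induction on $i$, an upper bound for the weights on $X'$ gives the same bound on $X$. Since $S$ is connected and solvable, we may therefore replace $G/S$ by $G$.

By the Lang map, the invariant cohomology of $G$ is the cohomology with compact support of $G$ with coefficients
$$g\mapsto K_1(B_1^0,gFB_1^0)\otimes K_2(B_2^0,gFB_2^0).$$
This complex is pulled back from $G/F(S)=\mathcal O_{\varphi(y)}$, so it is enough to bound the weights there. Up to a shift $\langle\cdot\rangle$, the cohomology there is the stalk at $(B_1^0,B_2^0)$ of
$$C_{w_1}*T_{w_0}^{-k}*T_{\varphi(y)}*T_{w_0}^k*C_{w_2^{-1}}=C_{w_1}*T_{y'}*C_{w_2^{-1}},\qquad y'=w_0^k\varphi(y)w_0^k.$$
The right side has weights $\le0$, which proves the bound.

By duality, it follows that
$$\mathrm{Hom}\big(R_\rho(C_{w_1}*T_{w_0}^k),\,R_\rho(C_{w_2}*T_{w_0}^k)\big)$$
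has weights $\le0$ for all $w_1,w_2$. Exchanging $w_1$ and $w_2$, we see that $j-\omega$ has one value for all $w$ and all bidegrees.

To find this value, take $w$ in the cell of $\rho$. By 2.1(a),(b), we can choose $w$ so that $R_\rho(C_w*T_{w_0}^k)$ is a nonzero $R_\rho(C_z)$ shifted by the bidegree $k(N_G-A_\rho,g_\rho)$. The value is therefore $ka_\rho$, and (a) is established.

**Theorem 2.3.** *Let $x$ be a path of slope $k/2$ for $L$, where $k\ge0$ is an integer. Let $\rho,\lambda$ be unipotent characters of $G^F,L^F$.*

(a) *$H(x)(\rho,\lambda)$ is concentrated in the bidegree*
$$j=k(N_G-N_L)-k(A_\rho-A_\lambda),\qquad\omega=k(g_\rho-g_\lambda).$$

(b) *For a family $\mathbf c'$ of $L^F$, the uniform projection of $\sum_{\lambda\in\mathbf c'}\dim H(x)(\rho,\lambda)\,\lambda$ is unchanged when $k$ is replaced by $k+2$.*

Since $\pi_{k/2}(\rho)=kA_\rho$, part (a) is Craven's formula for these slopes.

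We may take $x_0$ real. The sequence of parabolic subgroups is then $P,P^-,P,\dots$, with $k$ steps. Let $I$ be the type of $P$, and $w_I$ the longest element of $W_I$. Then $T_{w_0}^k=T_{w_I}^k*T_b$, where $b$ is the positive braid of this sequence.

View a complex $K$ for $L$ as a complex on the pairs of Borel subgroups which lie in a common parabolic subgroup of type $I$. Mapping Borel subgroups to the parabolic subgroups containing them gives, as in 1.3,
$$R^G(K*T_b)\cong H(x)\otimes_{L^F}R^L(K).\tag{c}$$
Take $K=C_z*T_{w_I}^k$, with $z\in W_I$ chosen so that $\lambda$ occurs in $R^L(K)$. Applying 2.2(a) to $G$ and to $L$, we find that every bidegree of $H(x)(\rho,\lambda)$ satisfies
$$j-\omega=k(a_\rho-a_\lambda).\tag{d}$$

Let $h_\lambda(v)$ be the Euler characteristic of $H(x)(\rho,\lambda)$, graded by weights. Apply 2.1(c) to both sides of (c). The element $[T_b]\varphi$ normalizes the Hecke algebra of $L$, and a power of it is a power of $[T_{w_0}]^2[T_{w_I}]^{-2}$. Let $E'$ be an irreducible representation of $W_I$ stable under the Frobenius map of $L$. On the multiplicity space of $E'$ in $E$, the eigenvalues of $[T_b]\varphi$ are therefore roots of unity times $v^{k(g_E-g_{E'})}$. Replacing $k$ by $k+2$ multiplies them by $v^{2(g_E-g_{E'})}$.

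The twisted traces of the various $E'_v$ are linearly independent. Hence
$$\sum_\lambda h_\lambda(v)\langle\lambda,R_{E'}\rangle=c_{E'}\,v^{k(g_\rho-g_{E'})},\tag{e}$$
where $c_{E'}$ is a constant which is the same for $k$ and $k+2$.

The number $a_\lambda$ is constant on $\mathbf c'$. By (d), the coefficient of $v^\omega$ in $\sum_{\lambda\in\mathbf c'}h_\lambda(v)\lambda$ is, up to sign, the character of an actual representation. If $\omega\ne k(g_\rho-g_\lambda)$, then by (e) this character is orthogonal to all uniform functions. The regular character is uniform, so the representation is zero.

Together with (d), this gives (a). Since $j$ changes by an even number when $k$ increases by $2$, (b) follows from (e). The theorem is proved.

## 3. Symbols and the function $\pi_\nu$

**3.1.** Let $G$ be classical again. A *site* is a pair $(b,p)$ with $b\ge0$ and $p\in\mathbf Z/2$ which is the image of a point of $\Gamma$. We call $b$ its *column* and $p$ its *row*. Each column has $e$ sites.

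A *diagram* $\Lambda$ is a finite set of sites, called its *beads*. For $e=1$ it is a $\beta$-set of a partition, and for $e=2$ it is a symbol. Let $\chi_\Lambda$ be the corresponding unipotent character [GM, Ch. 4]. We always use representatives in which sufficiently many initial columns are full.

For $e=2$, exchanging the rows gives a diagram $\Lambda^t$ with the same character. A column with exactly one bead is called *single*. If $\Lambda=\Lambda^t$, then $\chi_\Lambda$ denotes the sum of the two characters attached to $\Lambda$, or twice the trivial character in rank zero.

Let $(d,m)$ be the vector of slope $\nu$. A *move* $\mu$ of slope $\nu$ replaces a bead $z=(b,p)$ by the site $(b+d,p+m)$, which must be empty. Call the resulting diagram $\mu\Lambda$. For each other bead $y=(b+x,p+p')$, put
$$h(y)=\begin{cases}0&\text{if }x\le0,\\ \text{the integer}\equiv p'+1\bmod2\text{ nearest to }mx/d&\text{if }0<x<d,\\ m&\text{if }x\ge d.\end{cases}$$
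There is no tie, because $(d,m)$ is primitive in $\Gamma$. Define
$$\omega(\mu)=\tfrac m2\big(e(2b+d+1)-2|\Lambda|\big),\qquad j(\mu)=\omega(\mu)+\sum_yh(y).$$

**3.2.** Let $\lambda,\rho$ be irreducible constituents of $\chi_\Lambda,\chi_{\mu\Lambda}$. We claim:

(a) *$\omega(\mu)=2\nu(g_\rho-g_\lambda)$ and $j(\mu)=2\nu(N_G-N_L)-\pi_\nu(\rho)+\pi_\nu(\lambda)$.*

Identify the site $(b,p)$ with the monomial $(-1)^pu^b$, and let $z'$ be the new bead. By the degree formulas [GM, 4.3, 4.4], $D_\rho/D_\lambda$ is a constant times
$$\frac{P_G}{P_{G'}}\cdot\prod_{i=b+1}^{b+d}\theta_i^{-1}\cdot\prod_y\frac{z'-y}{z-y}.$$
Here $P_G$ is the order polynomial without its power of $u$. The polynomial $\theta_i$ is $u^i-1$ for $GL_n$, is $u^i-(-1)^i$ for $GU_n$, and is $u^{2i}-1$ for $e=2$.

On the three factors, $a+A$ takes the values
$$N_G-N_L+d,\qquad -ed(2b+d+1)/2,\qquad (|\Lambda|-1)d.$$
This gives the first formula.

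The second formula is now equivalent to $\beta(D_\rho/D_\lambda)=\sum h(y)$, where $\beta=\nu(a+A)-\delta_\nu$. Put $(\!(t)\!)=t-\lfloor t\rfloor-\frac12$ for $t\notin\mathbf Z$, and $(\!(t)\!)=0$ for $t\in\mathbf Z$. For $x\ge0$, counting zeros gives
$$\beta\big(u^c(u^x-(-1)^{p})\big)=2\nu c+(\!(x\nu+p/2)\!),$$
provided the polynomial is nonzero.

By primitivity, $\beta$ vanishes on the product of any $d$ consecutive $\theta_i$. So it vanishes on the second factor, and also on $P_G/P_{G'}$. For even orthogonal groups the latter has the extra factor $(u^n-\varepsilon)/(u^{n-d}-\varepsilon')$, on which $\beta$ vanishes because $\varepsilon=(-1)^m\varepsilon'$. The case $n=d$ is the same.

Finally, $z$ and $z'$ have the same value at $u=e^{2\pi i\nu}$. So $\beta((z'-y)/(z-y))$ is $0$ for $x\le0$, is $2\nu d=m$ for $x\ge d$, and is $2\nu x-2(\!(x\nu+p'/2)\!)$ otherwise. In each case it equals $h(y)$, and (a) follows.

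**3.3.** We claim:

(a) *If $2\nu$ is an integer, then $H_\nu(\chi_\Lambda)$ is the direct sum, over the moves $\mu$ of slope $\nu$, of $\chi_{\mu\Lambda}$ placed in bidegree $(j(\mu),\omega(\mu))$.*

All constituents are unipotent, by 2.3(c). By 2.3(a) and 3.2(a), only the multiplicities remain to be found.

For $\nu=0,\frac12$ the Euler characteristic of $H_\nu$ is Lusztig induction, up to sign. By the hook formula, due to Asai when $e=2$, it takes $\chi_\Lambda$ to $\sum_\mu\pm\chi_{\mu\Lambda}$; see [A] and [GM, 4.6]. Two moves give the same character only if $\Lambda=\Lambda^t$, and then their signs agree. Each multiplicity space lies in one degree, so (a) holds for these two slopes.

For the other slopes, fix $\rho$ and a family $\mathbf c'$. Let $\eta$ be the character in 2.3(b), and $\eta_0$ the corresponding character for slope $0$ or $\frac12$. They have the same uniform projection, and we must show that $\eta=\eta_0$.

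If $\mathbf c'$ has one element, that element is uniform and we are done. If $\eta_0=0$, then $\eta(1)=0$. Otherwise $e=2$, and we let $\Sigma$ be the set of single columns of the family.

The characters of $\mathbf c'$ are the $\chi_S$, where $S\subset\Sigma$ has a prescribed parity and complementary subsets are identified. The uniform almost characters are the $R_J$ with $J\subset\Sigma$ and $|J|=\lfloor|\Sigma|/2\rfloor$. By [L2, 4.5, 4.6, 4.18], the scalar products $\langle\chi_S,R_J\rangle$ all have the same nonzero absolute value, and
$$\langle\chi_S,R_J\rangle=(-1)^{|(S\triangle S')\cap(J\triangle J_0)|}\langle\chi_{S'},R_J\rangle.$$
Here $J_0$ consists of every second element of $\Sigma$.

By the case already treated, $\eta_0$ is either $\chi_{S_1}$, or $\chi_{S_1}+\chi_{S_2}$ with $S_1\triangle S_2=\{b,b+1\}$. Taking $J=J_0$ shows that $\eta$ has as many constituents as $\eta_0$. Hence, whenever the constituents of $\eta_0$ have equal scalar products with $R_J$, every constituent $\chi_S$ of $\eta$ has that scalar product too.

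In the first case this applies to all $J$. Exchanging an element of $J$ with one outside $J$ shows that $S\triangle S_1$ is $\emptyset$ or $\Sigma$. Thus $\eta=\eta_0$.

In the second case it applies to all $J$ containing exactly one of $b,b+1$. The same exchanges show that $S\triangle S_1$ contains both or neither of $b,b+1$, and all or none of the remaining elements. So $\chi_S$ is $\chi_{S_1}$ or $\chi_{S_2}$. A set $J$ containing neither or both of $b,b+1$ shows that their multiplicities in $\eta$ are equal. This completes the proof of (a).

## 4. The functors $H_\nu$

**Theorem 4.1.** *Let $G$ be classical and let $\nu\ge0$ be rational. For any diagram $\Lambda$ we have*
$$H_\nu(\chi_\Lambda)\cong\bigoplus_\mu\chi_{\mu\Lambda},$$
*where $\mu$ runs over the moves of slope $\nu$ on $\Lambda$, and the summand indexed by $\mu$ has bidegree $(j(\mu),\omega(\mu))$.*

The proof is given in 4.2–4.5.

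**4.2.** We use induction on $d$, for all ranks at once. By 3.3 we may assume that $2\nu\notin\mathbf Z$.

The vectors of two consecutive half-integral slopes form a basis of $\Gamma$. The usual construction of Farey fractions therefore gives $(d,m)=(d_1,m_1)+(d_2,m_2)$ as in 1.6, with
$$d_1m_2-d_2m_1=2/e.$$
The theorem holds for $\nu_1$ and $\nu_2$.

Fix $\Lambda$ and an irreducible character $\rho$. Form $M,M^\pm$ as in 1.6, with $\lambda$ replaced by $\chi_\Lambda$. A *route* is a succession of two moves, of slopes $\nu_1$ and $\nu_2$ in either order, leading from $\Lambda$ to a diagram of $\rho$.

The routes which begin with slope $\nu_1$ index a basis of $M^+$, and the others index a basis of $M^-$. (If $\rho$ has a diagram equal to its transpose, all multiplicities have a common factor $2$, which we ignore.) The bidegree of a route is the sum of the bidegrees of its moves. If the move of slope $\nu_i$ starts in column $b_i$, then the weight is
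$$e(m_1b_1+m_2b_2)+\text{a constant}.\tag{a}$$

All routes end in the same diagram, except that for even orthogonal groups they may end in two transposed diagrams. Indeed, in types $B,C$ the defect of the final symbol is odd and is determined modulo $4$ by $\Lambda$ and $m$.

**4.3.** Consider the multisets of columns of the beads of $\Lambda$ and of $\rho$. Suppose first that the second does not arise from the first by replacing some $b$ by $b+d$.

For any route, $\{b_1,b_2\}$ is then disjoint from $\{b_1+d_1,b_2+d_2\}$, so both multisets are determined. Hence $(b_1,b_2)$ is determined unless $d_1=d_2=1$. In that case $b_1,b_2$ may be exchanged. By 4.2(a) this changes the weight by $2|b_1-b_2|$, and disjointness gives $|b_1-b_2|\ne1$.

So 1.6(b) applies and $M=0$, as the theorem asserts.

**4.4.** Suppose now that the multiset changes by $b\mapsto b+d$. Each route consists of a move from column $b$ to column $b+d_i$ and a move from column $b+d_i$ to column $b+d$, in some order. We say that it has *kind* $i$ if the move from column $b$ has slope $\nu_i$.

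Put $\omega_0=\frac m2(e(2b+d+1)-2|\Lambda|)$. Since $\frac e2(d_1m_2-d_2m_1)=1$, routes of kind $1$ have weight $\omega_0+1$ and routes of kind $2$ have weight $\omega_0-1$. By 1.6(a), $M$ is concentrated in weight $\omega_0$. Moreover $M$ can be computed from either of the two weights $\omega_0\pm1$.

Call a route *straight* if its two moves use the same site in column $b+d_i$, and *bent* otherwise. A straight route has the effect of a move $\mu$ of slope $\nu$. Conversely, each such $\mu$ comes from exactly one straight route of each kind. If the intermediate site is empty, the bead passes through it. If it is occupied, its occupant moves first.

Put $j_0=j(\mu)$. By 3.2(a) this number depends only on $\Lambda$ and $\rho$. We claim that the straight routes lie in the following spaces and degrees.

| | intermediate site empty | intermediate site occupied |
|---|---|---|
| kind 1 | $M^+$, degree $j_0+1$ | $M^-$, degree $j_0$ |
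| kind 2 | $M^-$, degree $j_0-1$ | $M^+$, degree $j_0$ |

To check this, compare $h(y)$ for $\mu$ with the sum of its values for the two moves. For $y$ in a column $\le b$ or $\ge b+d$ they agree.

For $y=(b+x,p+p')$ with $0<x<d$ and $x\neq d_i$, the sum is given by the definition of $h(y)$ with the segment from $0$ to $(d,m)$ replaced by the broken line through $(d_i,m_i)$. The nearest integer of parity $p'+1$ changes only when the line passes a point $(x,t)$ with $t\equiv p'\bmod 2$. Such a point lies in $\Gamma$. The triangle $0,(d_i,m_i),(d,m)$ contains no point of $\Gamma$ other than its vertices. So the values agree again.

At $x=d_i$ the segment has height $m_1+2/(ed)$ for $i=1$, and $m_2-2/(ed)$ for $i=2$. A bead in that column outside the intermediate site contributes $m_i$ in both counts. An occupant of the intermediate site contributes $m_1+1$, respectively $m_2-1$, to $j(\mu)$. In the route, the two moving beads together contribute $m_i$. Adding the difference of weights gives the table.

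Suppose that there is no bent route of kind $2$. In weight $\omega_0-1$, the space $M^+$ is then concentrated in degree $j_0$ and $M^-$ in degree $j_0-1$. By 1.6(a), $M$ has bidegree $(j_0,\omega_0)$, and its dimension is the number of moves $\mu$. If there is no bent route of kind $1$, the weight $\omega_0+1$ gives the same conclusion. In both cases the theorem holds for $\Lambda,\rho$.

**4.5.** It remains to treat the case where bent routes of both kinds exist. We call the pair $(\Lambda,\rho)$ *exceptional* in this case.

A bent route of kind $i$ changes the row of the bead in the single column $b+d_i$. Its final diagram determines its kind; when $d_1=d_2=1$, use the parity of $m_i$. That diagram is not the end of any straight route. So the two kinds end in distinct transposed diagrams, $G$ is even orthogonal, and no move of slope $\nu$ leads to $\rho$. Comparing the two diagrams gives:

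(a) *$d_1\ne d_2$; the columns $b+d_1,b+d_2$ of $\rho$ are single; and $\rho$ has no single column beyond $b+d$.*

We must show that $M=0$. So far we know, in all ranks, that $H_\nu$ is given by the theorem apart from possible extra terms. These occur only at exceptional pairs, and they have the weight $\omega_0$ of 4.4.

Assume that $M\ne0$. Choose $i$ such that $d_i$ is the larger of $d_1,d_2$, so that $d_i<d<2d_i$. In a diagram of $\rho$, start at the bead in column $b+d_i$ and advance by the vector $(d_i,m_i)$ until an empty site is reached. This gives a move of slope $\nu_i$ from some column $c\in\{b+d_i,b+2d_i,\dots\}$. Let $\rho'$ be the resulting character.

The columns $b,\ b+d,\ c,\ c+d_i$ are distinct. By (a), the column $c+d_i>b+d$ is single in $\rho'$.

The vectors $(d,m),(d_i,m_i)$ form a basis of $\Gamma$. Consider the multiplicity spaces of $\rho'$ in $H_{\nu_i}H_\nu(\chi_\Lambda)$ and in $H_\nu H_{\nu_i}(\chi_\Lambda)$. Since $d\ne d_i$, the multisets of columns force $H_\nu$ to act from column $b$ and $H_{\nu_i}$ from column $c$. So both spaces are concentrated in one and the same weight. By 1.6(b) they are isomorphic.

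The terms given by pairs of moves are equally numerous in the two spaces, because moves in four distinct columns commute. The first space also has an extra term, coming from $M$. The second has none, since $\rho'$ does not satisfy (a) for the column $b$. This contradiction shows that $M=0$, and Theorem 4.1 is proved.

**Corollary 4.6.** *Let $G$ be classical. Let $L=Z^s\times G_{n-sd}$, where $Z$ and $d$ are attached to $\nu$ as in 1.4. Let $Y_\nu$ be the corresponding variety and $l$ its dimension. If $\lambda$ is a unipotent character of $L^F$, then a character $\rho$ can occur in $H^i_c(Y_\nu)\otimes_{L^F}\lambda$ only for*
$$i=2l-\pi_\nu(\rho)+\pi_\nu(\lambda),$$
*and only in the weight $2l-2\nu(a_\rho+A_\rho-a_\lambda-A_\lambda)$.*

Indeed, by 1.3(a) the functor defined by $Y_\nu$ is the $s$-th power of $H_\nu$. Apply Theorem 4.1, and add the formulas 3.2(a) along a sequence of $s$ moves. This also gives the multiplicities, as numbers of such sequences.

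Every unipotent pair of a classical group which is cuspidal for the order of $e^{2\pi i\nu}$ has the form $(L,\lambda)$ above [BMM, §3]. So Craven's conjecture holds for classical groups. Taking for $L$ a torus gives the disjointness conjectured in [BM] for these groups.

**4.7.** Let $G$ be unitary, symplectic or orthogonal. The elliptic $F$-conjugacy classes of $W$ are indexed by partitions $d_1\ge\dots\ge d_t$ of $n$. The parts are odd for $GU_n$, and their number has a prescribed parity for $SO_{2n}^\pm$. Let $w$ have minimal length in such a class, and let $X(w)$ be its Deligne–Lusztig variety. We claim:

(a) *$R\Gamma_c(X(w))\langle l(w)\rangle\cong H_{1/2d_1}H_{1/2d_2}\cdots H_{1/2d_t}(1)$.*

Let $x_i$ be the path of slope $1/2d_i$ on the $i$-th cycle, and let $x=x_1+\epsilon x_2+\dots+\epsilon^{t-1}x_t$. By 1.3(a), the right side of (a) is the cohomology of $Y(x)/T^F$. This quotient is the variety of a positive braid whose image in $W$ lies in the given class.

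Since the slopes are nondecreasing, $x$ is in good position in the sense of He and Nie [HN]. By their results, the length of the braid is the minimal length in the class, so the braid is a reduced element of minimal length. Any two such elements of an elliptic class are related by cyclic shifts [HN], and 1.2(ii) gives (a).

Thus each $H^i_c(X(w))$, with its weights, is obtained by counting sequences of moves with vectors $(d_t,1),\dots,(d_1,1)$. For $SO^\pm_{2n}$ the cohomology is stable under the full orthogonal group, so the convention of 1.4 loses nothing. A class which is not elliptic reduces to elliptic classes of Levi subgroups by Harish-Chandra induction.

For example, take $Sp_4$ and $t=1$. There are four moves. They give the Steinberg character, the cuspidal character, the reflection character and the trivial character, in the bidegrees $(0,-2),(0,0),(1,0),(2,2)$ respectively. This agrees with [L1].
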